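\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hardf}{f^{\dagger}}

\title{The Oracle Complexity of Higher-Order Convex Optimization\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many calls to a $k^{th}$-order oracle are needed to minimize, to accuracy $\eps$, a convex function on the unit ball of $\R^d$ whose $k^{th}$ derivative is $L$-Lipschitz. For deterministic and randomized algorithms alike the answer is
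\[
\Theta\Big(1+d\log\Big(1+\frac Nd\Big)\Big),\qquad
N=\min\Big\{\Big(\frac L\eps\Big)^{\frac{2}{3k+1}},\ \Big(\frac{L}{k^k\eps}\Big)^{\frac{2}{k+1}}\Big\}.
\]
This holds for all $k,d,L,\eps$, and the implied constants depend on none of them. When $N$ moderately exceeds $d$, the optimal algorithm is faster than both accelerated tensor methods and the center of gravity method, even for $k=1$. In high dimension we also prove the tight bound $\Omega(N)$ for quantum algorithms.
\end{abstract}

\section{Introduction}

Two families of methods compete in smooth convex optimization. Accelerated tensor methods exploit higher derivatives and converge at a polynomial rate that is free of the dimension. Cutting plane methods ignore smoothness and converge linearly, at a rate that degrades with the dimension. Agarwal and Hazan \cite{AH18} showed that in high dimension no algorithm, randomized or not, avoids a polynomial rate, and later work found the right exponent. These lower bounds use at least as many dimensions as queries, so they do not describe what happens once an algorithm can afford more queries than there are dimensions.

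In this paper we find the complexity for every dimension, accuracy and order of smoothness. Let $B$ be the Euclidean unit ball of $\R^d$. Call $f:B\to\R$ \emph{admissible} if it is convex, $k$ times differentiable, and
\[
\|\nabla^kf(x)-\nabla^kf(y)\|\le L\|x-y\|\qquad\text{for all }x,y\in B,
\]
where tensors carry the operator norm. A $k^{th}$-order algorithm adaptively queries points $x\in B$, receives $[f(x),\nabla f(x),\dots,\nabla^kf(x)]$, and finally outputs a point $\hat x\in B$. It \emph{succeeds} if $f(\hat x)\le\min_Bf+\eps$. Only queries are counted. Set
\begin{equation}\label{eq:N}
Q=\frac L\eps,\qquad N=\min\big\{Q^{2/(3k+1)},\ (Q/k^k)^{2/(k+1)}\big\}.
\end{equation}
For a ball of radius $R$, rescaling replaces $L$ by $LR^{k+1}$.

\begin{theorem}\label{thm:main}
There are absolute constants $c_1,c_2>0$ such that the following hold for all integers $k,d\ge1$ and all $L,\eps>0$.
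\begin{enumerate}
\item For every randomized $k^{th}$-order algorithm making at most $T$ queries, there is an admissible function on which it succeeds with probability at most
\[
\exp\Big(\frac{T+1}{2}-c_1\,d\log\Big(1+\frac Nd\Big)\Big).
\]
\item There is a deterministic $k^{th}$-order algorithm that succeeds on every admissible function and makes at most $c_2\,(1+d\log(1+N/d))$ queries.
\end{enumerate}
Hence the deterministic complexity, and the randomized complexity with success probability $2/3$, are both $\Theta(1+d\log(1+N/d))$.
\end{theorem}

The last sentence also uses that one query is always needed, since no point is $\eps$-optimal for both of the linear functions $\pm2\eps x_1$. The functions in part 1 are defined on all of $\R^d$ and have a global minimizer in $B$. The proof allows queries and outputs anywhere in $\R^d$, and it allows the oracle to reveal $f$ on an arbitrarily small neighborhood of the query. So, up to an additive constant, the theorem also covers unconstrained minimization with a minimizer in $B$.

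The first term in \eqref{eq:N} is the smaller one exactly when $N\ge k$. Thus for fixed $k$ and large $Q$ the complexity is
\[
\Theta\big(Q^{2/(3k+1)}\big)\ \text{ if } d\ge Q^{2/(3k+1)},\qquad
\Theta\Big(d\log\frac{2Q^{2/(3k+1)}}{d}\Big)\ \text{ otherwise.}
\]

\paragraph{Comparison to existing bounds.}
The lower bound of \cite{AH18} is $\Omega_k(Q^{2/(5k+1)})$. Arjevani, Shamir and Shiff \cite{ASS19} obtained $\Omega_k(Q^{2/(3k+1)})$ for deterministic algorithms. Garg, Kothari, Netrapalli and Sherif \cite{GKNS21} obtained $\Omega_k(Q^{2/(3k+1)}\log^{-2/3}Q)$ for randomized and quantum algorithms, in dimension roughly cubic in the number of queries. Recently Loginov et al.\ \cite{LGD26} proved randomized lower bounds of every order on the $\ell_1$ ball, with no logarithmic loss and in dimension linear in the number of queries. Their rate corresponds to $Q^{2/(3k+1)}$ after rescaling to the Euclidean ball, so we claim no novelty for the case of fixed $k$ and $d\gtrsim N$. None of these lower bounds exceeds $O(d)$.

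On the algorithmic side, $O_k(Q^{2/(3k+1)})$ queries suffice by \cite{KG22,CHJ22}, which remove a logarithm from \cite{MS13,GDG19}. The center of gravity method \cite{Lev65,New65} needs $O(d\log(1/\eps))$ queries for functions of bounded range. The better of the two is not optimal. At $N=d\log d$, for example, both guarantees are of order $d\log d$, while the true complexity is $\Theta(d\log\log d)$.

To our knowledge, the new contributions are the matching upper and lower bounds throughout the range $N>d$, and the sharp dependence on $k$. In addition, Theorem~\ref{thm:quantum} removes the logarithm from the quantum lower bound of \cite{GKNS21}. We do not determine the quantum complexity in low dimension.

\subsection{Related work}

The oracle model is due to Nemirovski and Yudin \cite{NY83}, who proved $\Omega(d\log(1/\eps))$ bounds for nonsmooth functions by nesting hard instances at shrinking scales. Braun, Guzm\'an and Pokutta \cite{BGP17} gave a randomized version based on guessing hidden strings, and our hard function hides one string per coordinate in a similar way. Bai \cite{Bai26} uses successive scales for deterministic high-dimensional bounds under uniform convexity.

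Local smoothing of a piecewise linear function is the method of \cite{GN15,AH18,GKNS21,CGM24}. Two devices that we use appear in \cite{LGD26}: a compactly supported product kernel with dimension-free derivative bounds, and hidden random offsets that stop a randomized algorithm from creating ties.

Cuts have been combined with acceleration in \cite{Lan15,BL16,LGD26}, and with subgradient steps in \cite{RN23}. Our basic step is a Monteiro--Svaiter step \cite{MS13} restricted to a ball, in the spirit of \cite{CJJ20}. The treatment of centers outside $B$ is the reduction of Cutkosky \cite{Cut20}.

\subsection{Overview of Techniques}

For the lower bound, each coordinate of the minimizer encodes $J$ random signs at geometrically shrinking scales. Each sign contributes a V-shaped piece with a random offset, and the hard function is a smoothed maximum of the pieces. Smoothing lets a query see the maximum on a small cube. We simulate this view with \emph{probes}, each of which tests one value of one offset. If an offset has $w$ possible values, then a query costs $O(w)$ probes on average, while success requires $\Omega(w)$ probes per sign. To get the right dependence on $k$, we split the coordinates into up to $k$ blocks whose slopes decay geometrically. This costs only a factor $2^{O(k)}$ per scale in $Q$, and it permits a smoothing radius up to $k$ times larger.

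For the upper bound, an accelerated step with momentum parameter $1/a$ has one of two outcomes. Either it shrinks the optimality gap by a factor $1-1/a$, or it yields a cut whose margin is $a$ times the length of the step. We place the cuts at centroids of a Gaussian measure. By the Khatri--\v{S}id\'ak inequality, cuts of margin $\mu$ preserve a set whose measure is comparable to that of a ball of radius about $\mu\sqrt d$ rather than $\mu$, up to a mild factor per cut. This is the source of the division by $d$ inside the logarithm.

The algorithm cannot tell the two outcomes apart without knowing the optimal value, and a search for that value would cost another logarithm. We therefore add the optimal value as one more coordinate and weight it by the $a^{th}$ power of the gap. Both outcomes then reduce a single log-concave potential by a constant factor. The algorithm computes exact centroids and minimizes polynomials, and we make no claim about its running time.

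\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and collects the tools. Section~\ref{sec:construction} builds the hard function, and Section~\ref{sec:lower} proves part 1 of Theorem~\ref{thm:main}. Section~\ref{sec:upper} proves part 2. Section~\ref{sec:quantum} treats quantum algorithms.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Norms are Euclidean unless marked, $\log$ is the natural logarithm, $[n]=\{1,\dots,n\}$ and $t_+=\max\{t,0\}$. Constants hidden by $O(\cdot)$ are absolute. We write $C_\delta(x)=\{y:\|y-x\|_\infty\le\delta\}$. For $t>0$ let
\[
\Psi(t)=\max\{k,t\}^k\,t^{(k+1)/2}.
\]
This function is increasing, and \eqref{eq:N} says that $\Psi(N)=Q$. For $\lambda\ge1$,
\begin{equation}\label{eq:psi}
\lambda^{(k+1)/2}\,\Psi(t)\le\Psi(\lambda t)\le\lambda^{2k}\,\Psi(t).
\end{equation}

\subsection{Smoothing}

Let $\phi(t)=\cos^2(\pi t/2)$ for $|t|\le1$ and $\phi(t)=0$ otherwise. This is a continuously differentiable probability density.

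\begin{definition}[Smoothing operator]
Given $\delta>0$, put $\eta=\delta/(2k)$ and $\rho(x)=\prod_i\eta^{-1}\phi(x_i/\eta)$. Define $S_\delta F=F*\rho*\cdots*\rho$, with $k$ copies of $\rho$.
\end{definition}

\begin{lemma}\label{lem:smooth}
Let $F:\R^d\to\R$ be convex and $1$-Lipschitz.
\begin{enumerate}
\item $S_\delta F$ is convex and $S_\delta F\ge F$.
\item $S_\delta F$ is $k$ times differentiable and $\nabla^kS_\delta F$ is $(2\pi k/\delta)^k$-Lipschitz.
\item If a continuous function $F'$ equals $F$ on $C_\delta(x)$, then $S_\delta F'=S_\delta F$ on a neighborhood of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $S_\delta F(x)=\E F(x+\zeta)$ for a symmetric random vector $\zeta$ with $\|\zeta\|_\infty\le\delta/2$. This gives part 3, and with Jensen's inequality it gives part 1.

For part 2, let $\xi$ have density $\rho$. Then $\partial_h\rho(\xi)/\rho(\xi)=\sum_ih_iY_i$, where the variables $Y_i=\phi'(\xi_i/\eta)/(\eta\,\phi(\xi_i/\eta))$ are independent, have mean zero, and satisfy
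\[
\E Y_i^2=\frac1{\eta^2}\int_{-1}^1\frac{\phi'(t)^2}{\phi(t)}\,dt=\frac{\pi^2}{\eta^2}\int_{-1}^1\sin^2(\pi t/2)\,dt=\frac{\pi^2}{\eta^2}.
\]
By Cauchy--Schwarz, $\int|\partial_h\rho|\le\pi\|h\|/\eta$. Each copy of $\rho$ absorbs one derivative:
\[
\nabla^kS_\delta F(\cdot)[h_1,\dots,h_k]=F*\partial_{h_1}\rho*\cdots*\partial_{h_k}\rho .
\]
Convolution with an integrable function multiplies the Lipschitz constant by at most its $L^1$ norm. For unit vectors $h_i$ the right side is therefore $(\pi/\eta)^k$-Lipschitz.
\end{proof}

\subsection{Log-concave measures}

The upper bound relies on two published inequalities.

\begin{fact}[Gr\"unbaum's inequality, {\cite[Lemma 5.12]{LV07}}]\label{fact:grunbaum}
Under a log-concave probability density on $\R^m$, a halfspace whose boundary contains the centroid has probability between $1/e$ and $1-1/e$.
\end{fact}

\begin{fact}[Khatri--\v{S}id\'ak inequality, \cite{Kha67,Sid67}]\label{fact:sidak}
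For centered jointly Gaussian variables $Z_1,\dots,Z_T$ and $t_1,\dots,t_T\ge0$, we have $\Pr(|Z_i|\le t_i\text{ for all }i)\ge\prod_i\Pr(|Z_i|\le t_i)$.
\end{fact}

\section{Construction of the hard function}\label{sec:construction}

The construction has three positive integer parameters: the number of blocks $b$, the block size $w$, and the number of levels $J$. We assume that $n=bw$ is at most $d$, and we split $[n]$ into blocks $I_1,\dots,I_b$ of size $w$. For $0\le j\le J$ and $s\ge0$ let
\[
r_j=\frac{8^{-j}}{\sqrt n},\qquad G_s=64^{-s},\qquad \delta=\frac{r_J}{16w}.
\]
A \emph{piece} is a pair $(i,j)$ with $i\in[n]$ and $0\le j\le J$, and $j$ is its \emph{level}. Its \emph{stage} is $s(i,0)=0$ at level $0$, and $s(i,j)=(j-1)b+m$ for $j\ge1$ and $i\in I_m$. Each stage from $1$ to $bJ$ thus consists of $w$ pieces of one level, and higher levels come at later stages.

For each piece with $j\ge1$, draw a sign $\sigma_{ij}\in\{-1,1\}$ and an offset $K_{ij}\in[w]$, all uniformly and independently. Put $K_{i0}=w$. Define
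\[
c_{ij}=\sum_{l=1}^j\sigma_{il}r_l,\qquad
p_{ij}(x)=G_{s(i,j)}\Big(|x_i-c_{ij}|-\frac{r_j}{4}\Big(1+\frac{K_{ij}}{w}\Big)\Big).
\]
The subtracted term lies in $[r_j/4,r_j/2]$, and $|c_{ij'}-c_{ij}|\le r_j/7$ whenever $j'\ge j$. The hard function is
\[
\hardf=S_\delta F,\qquad\text{where}\quad F(x)=\max\Big\{0,\ \max_{i,j}p_{ij}(x)\Big\}.
\]

\begin{observation}\label{obs:smooth}
The function $\hardf$ is convex, $\hardf\ge F\ge0$, and $\nabla^k\hardf$ is Lipschitz with constant $L_0=(2\pi k/\delta)^k$.
\end{observation}

This is Lemma~\ref{lem:smooth}, as $F$ is convex and $1$-Lipschitz.

\begin{observation}\label{obs:min}
The point $x^*=(c_{1J},\dots,c_{nJ},0,\dots,0)$ lies in $B$, and $\hardf(x^*)=0$.
\end{observation}

Indeed $\|x^*\|\le\sqrt n\,r_0/7<1$. For $y\in C_\delta(x^*)$ we have $|y_i-c_{ij}|\le r_j/7+r_j/16<r_j/4$, so $F$ vanishes on that cube.

Say that $x$ \emph{misses} a piece $(i,j)$ with $j\ge1$ if $\sigma_{ij}(x_i-c_{i,j-1})\le0$. We always have
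\begin{equation}\label{eq:miss}
|x_i-c_{ij}|\le|x_i-c_{i,j-1}|+r_j,\quad\text{with equality if $x$ misses $(i,j)$.}
\end{equation}
The next lemma shows that a missed piece, together with the previous level, hides all later stages.

\begin{lemma}\label{lem:hide}
Suppose that $x$ misses $(i,j)$, and let $s=s(i,j)$. Then for every $y\in C_\delta(x)$:
\begin{enumerate}
\item $p_{ij}(y)\ge G_sr_j/4$;
\item $p_{i'j'}(y)\le\max\{p_{ij}(y),\,p_{i',j-1}(y)\}$ for every piece with $s(i',j')>s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:miss}, $p_{ij}(y)\ge G_s(r_j-\delta-r_j/2)\ge G_sr_j/4$.

For part 2, note that $j'\ge j$. With $t=|y_{i'}-c_{i',j-1}|$ we get $p_{i'j'}(y)\le G_s(t+r_{j-1})/64$. If $t\le r_{j-1}$, this is at most $G_sr_{j-1}/32=G_sr_j/4$, and part 1 applies. If $t>r_{j-1}$, it is at most $G_st/32\le G_s(t-r_{j-1}/2)$. The last quantity is at most $p_{i',j-1}(y)$, because $s(i',j-1)<s$.
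\end{proof}

\section{Main Lower Bound and Proof}\label{sec:lower}

Part 1 of Theorem~\ref{thm:main} is a rescaling of the following statement.

\begin{theorem}\label{thm:lower}
Let $\eps_0=G_{bJ}r_J/4$. Consider a deterministic algorithm that makes $T$ queries in $\R^d$, each answered by the germ of $\hardf$ at the query point, and then outputs $\hat x\in\R^d$. Over the random signs and offsets,
\[
\Pr\big(\hardf(\hat x)<\eps_0\big)\le\exp\Big(\frac{T+1}2-\frac{nJ}{17}\Big).
\]
\end{theorem}

We first deduce the lower bound in the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
We take $c_1=2^{-39}$. If $N<2^{32}$, then $d\log(1+N/d)<2^{32}$ and the claimed bound exceeds $1$. Otherwise set
\[
m=\min\{d,\lfloor2^{-32}N\rfloor\},\qquad J=\Big\lfloor\frac1{32}\log_2\frac Nm\Big\rfloor,\qquad b=\min\{k,m\},\qquad w=\Big\lfloor\frac mb\Big\rfloor .
\]
These are positive integers. They satisfy $m/2\le n\le m\le d$, $kw\le\max\{k,m\}$ and $2^{32J}m\le N$. Using $b\le k$, $32\pi<2^7$ and \eqref{eq:psi},
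\[
\frac{L_0}{\eps_0}=4(32\pi)^k\,8^{(k+1)J}\,64^{bJ}\,(kw)^kn^{(k+1)/2}
<2^{16(k+1)J}\,\Psi(m)\le\Psi(2^{32J}m)\le Q .
\]
By Observations~\ref{obs:smooth} and~\ref{obs:min}, the function $f=(L/L_0)\hardf$ is admissible and has minimum $0$. Success on $f$ implies $\hardf(\hat x)\le L_0/Q<\eps_0$. Apply Theorem~\ref{thm:lower} for each value of the algorithm's random seed and average. This gives one choice of signs and offsets for which the success probability is at most $\exp((T+1)/2-mJ/34)$.

It remains to bound $mJ$. If $m=d$, then $J\ge\frac1{64}\log_2(N/d)\ge\frac1{64}\log(1+N/d)$. If $m<d$, then $m\ge2^{-33}N\ge2^{-33}d\log(1+N/d)$. In both cases $mJ/34\ge c_1d\log(1+N/d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We answer the queries by a procedure that uncovers the signs and offsets gradually. Initially the pieces of level $0$ are \emph{open} and all others are \emph{closed}. Each closed piece has a counter $t_{ij}$, initially $0$. To \emph{probe} a closed piece is to increase its counter by one and test whether it now equals $K_{ij}$. If it does, the piece becomes open and $\sigma_{ij}$ is disclosed. The \emph{transcript} is the list of all probes made so far and their outcomes.

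A point $x$ is \emph{served} as follows.
\begin{enumerate}
\item If no piece is closed, stop. Otherwise let $s$ be the first stage that has a closed piece, and let $j$ be its level. Among the closed pieces $(i,j)$ of stage $s$, probe the one that maximizes
\[
u_i=|x_i-c_{i,j-1}|+r_j-\frac{r_j}4\Big(1+\frac{t_{ij}+1}{w}\Big),
\]
breaking ties by index. If the probe opens a piece that $x$ misses, go to step 2. Otherwise repeat step 1.
\item Probe once each piece of stage $s$ that is still closed, and stop.
\end{enumerate}
All pieces of level below $j$ are open during step 1, so $c_{i,j-1}$ is known. Hence each choice of a probe depends only on $x$ and the transcript. For the same reason the transcript determines $p_{ij}$ for every open piece.

We serve the $T$ queries in order and then serve $\hat x$. Let $Y$ be the total number of probes, and put $\lambda=1/(4w)$. The proof rests on two claims.

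\begin{claim}\label{claim:consistent}
After $x$ is served, $x$ and the transcript determine $F$ on $C_\delta(x)$. If step 2 was reached, then $\hardf(x)\ge\eps_0$.
\end{claim}

\begin{claim}\label{claim:cost}
$\E\,e^{\lambda Y}\le e^{T+1}$.
\end{claim}

Let $Z=\sum_{i\in[n],j\in[J]}K_{ij}$. If $\hardf(\hat x)<\eps_0$, then by Claim~\ref{claim:consistent} the service of $\hat x$ stopped in step 1. In that case every piece is open, so $Y=Z$. The $nJ$ offsets are independent, and each satisfies
\[
\E\,e^{-\lambda K_{ij}}\le\int_0^1e^{-t/4}\,dt=4(1-e^{-1/4})<e^{-2/17}.
\]
By Claim~\ref{claim:cost} and Cauchy--Schwarz,
\[
\Pr(Y=Z)\le\E\,e^{\lambda(Y-Z)/2}\le\big(\E\,e^{\lambda Y}\,\E\,e^{-\lambda Z}\big)^{1/2}\le\exp\Big(\frac{T+1}2-\frac{nJ}{17}\Big).\qedhere
\]
\end{proof}

We turn to the two claims.

\begin{proof}[Proof of Claim~\ref{claim:consistent}]
If the service stops in step 1, all of $F$ is known. Otherwise let $(i,j)$ be the missed piece, of stage $s$, that ended step 1. Let $u_i,u_{i'},t_{i'j}$ denote the values just before that probe. The probe opened $(i,j)$, so \eqref{eq:miss} gives $p_{ij}(x)=G_su_i$. We show that on $C_\delta(x)$ each piece that remains closed is bounded by a maximum of open pieces.

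There are no closed pieces before stage $s$. Pieces after stage $s$ are handled by part 2 of Lemma~\ref{lem:hide}, since level $j-1$ is open. A piece $(i',j)$ of stage $s$ that survives step 2 has $K_{i'j}\ge t_{i'j}+2$. By \eqref{eq:miss} and $u_{i'}\le u_i$,
\[
p_{i'j}(x)\le G_s\Big(u_{i'}-\frac{r_j}{4w}\Big)\le p_{ij}(x)-4G_s\delta .
\]
Both functions vary by at most $G_s\delta$ from their values at $x$ within $C_\delta(x)$. So $p_{i'j}\le p_{ij}$ on the cube.

Thus $F$ agrees on $C_\delta(x)$ with the maximum of $0$ and the open pieces. Finally, part 1 of Lemma~\ref{lem:hide} gives $\hardf(x)\ge F(x)\ge G_sr_j/4\ge\eps_0$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:cost}]
By Claim~\ref{claim:consistent} and part 3 of Lemma~\ref{lem:smooth}, the answer to each query is determined once the query has been served. By induction, the point being served and the next probe are functions of the transcript alone. The signs and offsets consistent with a transcript are therefore exactly those that take the disclosed values on open pieces and have $K_{ij}>t_{ij}$ on closed pieces. Conditionally on the transcript, a closed piece thus has a uniform sign and an independent offset that is uniform on $\{t_{ij}+1,\dots,w\}$.

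It follows that each probe in step 1 opens its piece with conditional probability at least $1/w$. Given that it does, the piece is missed with probability at least $1/2$. So, conditionally on all earlier services, the number of probes in step 1 is stochastically dominated by a geometric variable $X\ge1$ with success probability $1/(2w)=2\lambda$. Since $e^{-\lambda}\ge1-\lambda$,
\[
\E\,e^{\lambda X}=\frac{2\lambda}{e^{-\lambda}-1+2\lambda}\le2 .
\]
Step 2 makes fewer than $w$ probes. Each of the $T+1$ services therefore multiplies the expectation by at most $2e^{1/4}<e$.
\end{proof}

\section{A Matching Upper Bound}\label{sec:upper}

Fix an admissible $f$, a minimizer $x^*\in B$, and $f^*=f(x^*)$. Given a target accuracy $\eps$ and a real parameter $a\ge1$, define
\begin{equation}\label{eq:params}
r=\Big(\frac{k!\,\eps}{4aL}\Big)^{1/(k+1)},\qquad\mu=ar,\qquad\kappa=\frac4{d\mu^2}.
\end{equation}
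Since $k!\ge(k/e)^k$ and $4e^k\le4^{k+1}$,
\begin{equation}\label{eq:kappa}
\kappa\le\frac{64}d\Big(\frac{L}{(ak)^k\,\eps}\Big)^{2/(k+1)}.
\end{equation}

\begin{theorem}\label{thm:upper}
A deterministic algorithm can find $y\in B$ with $f(y)\le f^*+\eps$ within either of the following budgets.
\begin{enumerate}
\item $O(1+d\log(1+\kappa))$ queries, where $a=1$.
\item $O(a\log(4\Delta/\eps)+d\log(1+\kappa))$ queries, for any $a\ge1$, given $\Delta\ge\eps$ and a point $y_0\in B$ with $f(y_0)\le f^*+\Delta$.
\end{enumerate}
\end{theorem}

As before, we first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
Write $\eps(t)=L/\Psi(t)$, so that the goal is accuracy $\eps(N)$. For $0<t'\le t$, consider Theorem~\ref{thm:upper} with target $\eps(t)$ and $a=\max\{1,t'/k\}$. By \eqref{eq:kappa},
\begin{equation}\label{eq:kappa2}
\kappa\le\frac{64\,t}d\Big(\frac{\max\{k,t\}}{\max\{k,t'\}}\Big)^{2k/(k+1)}\le\frac{64\,t}{d}\Big(\frac t{t'}\Big)^2 .
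\end{equation}
Let $m=\min\{N,d\}$. For $t=N$ and $t'=m$, the right side of \eqref{eq:kappa2} is $64N/d$ or $64(N/d)^3$. In both cases
\begin{equation}\label{eq:kappa3}
d\log(1+\kappa)=O(d\log(1+N/d)).
\end{equation}
If $m\le k$, this choice has $a=1$, and part 1 of Theorem~\ref{thm:upper} finishes the proof.

Suppose that $m>k$. Choose $I\ge1$ so that the numbers $t_i=2^{i-I}m$ satisfy $k/2<t_0\le k$. Part 1 with $t=t'=t_0$ reaches accuracy $\eps(t_0)$ in $O(1+t_0)$ queries. For $i=1,\dots,I$, run part 2 from the previous output, with $t=t'=t_i$ and $\Delta=\eps(t_{i-1})$. Here $a=t_i/k$, $d\kappa\le64t_i$, and $\Delta/\eps(t_i)\le4^k$ by \eqref{eq:psi}. So this run makes $O(t_i)$ queries. In total we reach accuracy $\eps(m)$ in $O(m)$ queries, and $m\le d\log_2(1+N/d)$.

If $N\le d$ we are done. Otherwise run part 2 once more, with $t=N$, $t'=d$ and $\Delta=\eps(d)$. Now $a=d/k$ and $\Delta/\eps(N)\le(N/d)^{2k}$, so $a\log(4\Delta/\eps(N))=O(d\log(1+N/d))$. The other term is bounded by \eqref{eq:kappa3}.
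\end{proof}

The proof of Theorem~\ref{thm:upper} needs two lemmas. The first supplies the cuts.

\begin{lemma}\label{lem:step}
Given $y\in B$ and $z\in\R^d$, two queries suffice to compute a point $y^+\in B$, its value $f(y^+)$, and a vector $g\in\R^d$ such that
\begin{equation}\label{eq:step}
\ip g{z-x^*}\ge\mu\|g\|+f(y)-f^*-a\big(f(y)-f(y^+)\big)-\frac\eps2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z'$ be the projection of $z$ onto $B$, and query $x=(1-1/a)y+z'/a$. Let $P$ be the Taylor polynomial of degree $k$ of $f$ at $x$. Let $y^+$ minimize $P$ over the intersection of $B$ with the ball of radius $r$ around $x$, and query $y^+$.

The two balls share an interior point, so the normal cone of their intersection is the sum of their normal cones. Hence we can choose $\nu$ in the normal cone of $B$ at $y^+$ and $\lambda\ge0$ with
\[
\nabla P(y^+)+\nu+\lambda(y^+-x)=0,
\]
where $\lambda=0$ unless $\|y^+-x\|=r$. Put $g_0=\nabla f(y^+)+\nu$ and $\theta=Lr^k/k!$. By Taylor's theorem, $g_0-\lambda(x-y^+)=\nabla f(y^+)-\nabla P(y^+)$ has norm at most $\theta$. Therefore $\|g_0\|\le\lambda r+\theta$ and
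\[
\ip{g_0}{x-y^+}\ge\lambda r^2-r\theta\ge r\|g_0\|-2r\theta .
\]
The point $v=(1-1/a)y+x^*/a$ lies in $B$, so $\ip\nu{y^+-v}\ge0$. By convexity,
\[
\ip{g_0}{y^+-v}\ge f(y^+)-f(v)\ge f(y^+)-(1-1/a)f(y)-f^*/a .
\]
Add the last two displays and multiply by $a$. Since $a(x-v)=z'-x^*$ and $2ar\theta=\eps/2$, we obtain \eqref{eq:step} with $g_0,z'$ in place of $g,z$.

If $z\in B$, take $g=g_0$. Otherwise $z'=z/\|z\|$, and we take $g=g_0+\tau z'$ with $\tau=(-\ip{g_0}{z'})_+$. Then $\|g\|\le\|g_0\|$ and $\ip g{z-z'}\ge0$. Also $\ip{z'}{z'-x^*}\ge0$, so
\[
\ip g{z-x^*}\ge\ip g{z'-x^*}\ge\ip{g_0}{z'-x^*}.\qedhere
\]
\end{proof}

The second lemma bounds from below the measure of a set that survives all cuts. Let $\gamma$ be the centered Gaussian measure on $\R^d$ with covariance $\sigma^2I$, where $\sigma^2=\mu^2/4+1/d$.

\begin{lemma}\label{lem:slabs}
For any $g_0,\dots,g_{T-1}\in\R^d$, the set
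\[
U=\{v\in\R^d:|\ip{g_t}{v-x^*}|\le\mu\|g_t\|\text{ for all }t\}
\]
satisfies $\gamma(U)\ge0.95^T(1+\kappa)^{-d}$.
\end{lemma}

\begin{proof}
The set $U_0=U-x^*$ is symmetric. Averaging the density over $v$ and $-v$ gives
\[
\gamma(U)=e^{-\|x^*\|^2/(2\sigma^2)}\int_{U_0}\cosh\big(\ip{x^*}v/\sigma^2\big)\,d\gamma(v)\ge e^{-1/(2\sigma^2)}\gamma(U_0).
\]
Here $1/(2\sigma^2)=\frac d2\cdot\frac\kappa{1+\kappa}\le\frac d2\log(1+\kappa)$. Let $\gamma_0$ be the centered Gaussian measure with covariance $(\mu^2/4)I$. Since $\sigma^2=(1+\kappa)\mu^2/4$, comparing densities gives $\gamma\ge(1+\kappa)^{-d/2}\gamma_0$. A Gaussian variable lies within two standard deviations of its mean with probability above $0.95$. So $\gamma_0(U_0)\ge0.95^T$ by Fact~\ref{fact:sidak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Both parts use the numerical inequality $\log(0.95/0.77)>1/5$.

\medskip\noindent\textbf{Part 1.}
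Start with $D_0=\R^d$. At step $t$, let $z_t$ be the centroid of $\gamma$ restricted to $D_t$. Lemma~\ref{lem:step} with $a=1$, $y=0$ and $z=z_t$ returns $y_t^+$ and $g_t$ with
\[
\ip{g_t}{z_t-x^*}\ge\mu\|g_t\|+f(y_t^+)-f^*-\eps/2 .
\]
If $g_t=0$, then $y_t^+$ is $\eps$-optimal and we output it. Otherwise let $D_{t+1}=D_t\cap\{v:\ip{g_t}{v-z_t}\le0\}$. After $T$ steps, output the best of the points $y_t^+$.

Fact~\ref{fact:grunbaum} gives $0<\gamma(D_t)\le0.77^t$. If no $y_t^+$ is $\eps$-optimal, then $\ip{g_t}{z_t-x^*}\ge\mu\|g_t\|$ for every $t$, and so $D_T$ contains the set $U$ of Lemma~\ref{lem:slabs}. This forces $T\le5d\log(1+\kappa)$. Any larger $T$ therefore works.

\medskip\noindent\textbf{Part 2.}
We maintain a point $y_t\in B$ and a convex set $D_t\subseteq\R^d\times\R$, starting from $y_0$ and $D_0=\R^d\times[f(y_0)-\Delta,\infty)$. The potential is
\[
\Phi_t=\int_{D_t}\big(f(y_t)-\ell\big)_+^a\,d\gamma(v)\,d\ell,\qquad\text{so that}\quad\Phi_0\le\Delta^{a+1}.
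\]
If $\Phi_t=0$, output $y_t$. Otherwise the integrand, restricted to $D_t$ and normalized, is a log-concave probability density on $\R^{d+1}$. Let $(z_t,\ell_t)$ be its centroid, and note that $\ell_t<f(y_t)$. Apply Lemma~\ref{lem:step} to $y_t$ and $z_t$ to get $y^+$ and $g_t$. Then take one of two actions.
\begin{itemize}
\item \emph{Descent.} If $a(f(y_t)-f(y^+))\ge f(y_t)-\ell_t$, set $y_{t+1}=y^+$ and $D_{t+1}=D_t$.
\item \emph{Cut.} Otherwise set $y_{t+1}=y_t$ and $D_{t+1}=D_t\cap\{(v,\ell):\ip{g_t}{v-z_t}\le\ell-\ell_t\}$.
\end{itemize}
After $T$ steps, output $y_T$.

\emph{The potential falls in both cases.} A cut passes through the centroid, so $\Phi_{t+1}\le(1-1/e)\Phi_t$ by Fact~\ref{fact:grunbaum}. In a descent the integrand increases nowhere, and for $\ell_t\le\ell<f(y_t)$ we have
\[
f(y^+)-\ell\le f(y_t)-\ell-\frac{f(y_t)-\ell_t}a\le\Big(1-\frac1a\Big)\big(f(y_t)-\ell\big).
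\]
So on the halfspace $\{\ell\ge\ell_t\}$ the integrand is multiplied by at most $(1-1/a)^a\le1/e$. That halfspace carries at least a $1/e$ fraction of $\Phi_t$. In both cases,
\[
\Phi_{t+1}\le\big(1-e^{-1}(1-e^{-1})\big)\Phi_t\le0.77\,\Phi_t .
\]

\emph{The potential stays large until the goal is reached.} Let $U$ be the set of Lemma~\ref{lem:slabs} for $g_0,\dots,g_{T-1}$. Take $v\in U$ and $\ell\ge f^*+\eps/2$. Then $(v,\ell)\in D_0$. If step $t$ is a cut, then \eqref{eq:step} gives $\ip{g_t}{z_t-x^*}\ge\mu\|g_t\|+\ell_t-f^*-\eps/2$. Hence
\[
\ip{g_t}{v-z_t}=\ip{g_t}{v-x^*}-\ip{g_t}{z_t-x^*}\le f^*+\eps/2-\ell_t\le\ell-\ell_t ,
\]
and so $(v,\ell)\in D_T$. If $f(y_T)>f^*+\eps$, integrating over $U\times[f^*+\eps/2,\,f^*+3\eps/4]$ gives
\[
\Phi_T\ge(\eps/4)^{a+1}\,0.95^T(1+\kappa)^{-d}.
\]
In particular, if the algorithm stops early because the potential vanishes, then its output is $\eps$-optimal. Otherwise we compare with $\Phi_T\le0.77^T\Delta^{a+1}$ and find that $y_T$ is $\eps$-optimal as soon as
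\[
T>5\big((a+1)\log(4\Delta/\eps)+d\log(1+\kappa)\big).
\]
The algorithm makes $2T+1$ queries, counting the one at $y_0$.
\end{proof}

\section{Lower Bounds against Quantum Algorithms}\label{sec:quantum}

A quantum algorithm with $P$ parallel queries alternates fixed unitaries with an oracle $O_f=\sum_{\mathbf x}|\mathbf x\rangle\langle\mathbf x|\otimes U_{f,\mathbf x}$, and ends with a measurement that outputs a point of $B$. Here $\mathbf x$ ranges over a finite set of $P$-tuples of points of $B$. The unitary $U_{f,\mathbf x}$ depends only on the value and first $k$ derivatives of $f$ at those points. Each application of $O_f$ is one \emph{round}. The case $P=1$ is the usual quantum query model.

\begin{theorem}\label{thm:quantum}
Let $N\ge2^{16}$ and $d\ge N^3\log(NP)$. Every quantum algorithm with fewer than $\lfloor2^{-16}N\rfloor$ rounds of $P$ parallel queries succeeds with probability less than $1/3$ on some admissible function.
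\end{theorem}

This is tight by part 2 of Theorem~\ref{thm:main}. The proof is the hybrid argument of \cite{BBBV97}, used as in \cite{GKNS21}. What changes is the hard function, which has decaying slopes and is smoothed by $S_\delta$.

\begin{proof}
Put
\[
n=\lfloor2^{-16}N\rfloor,\qquad\alpha=\frac1{2\sqrt n},\qquad\beta=\min\Big\{1,\frac kn\Big\},\qquad\delta=\frac{\alpha\beta}6 .
\]
Let $V$ be a uniformly random $d\times n$ matrix with orthonormal columns $v_1,\dots,v_n$. For $t\in[n]$ define functions on $\R^n$ and $\R^d$ by
\[
H_t(z)=\max\Big\{0,\ \max_{i\le t}\,(1+\beta)^{-i}(z_i+\alpha)\Big\},\qquad f_t(x)=(S_\delta H_t)(V^\top x).
\]
The function $f_t$ depends only on $v_1,\dots,v_t$.

\medskip\noindent\textbf{Smoothness and suboptimality.}
By Lemma~\ref{lem:smooth}, $f_n$ is convex and nonnegative, and its $k^{th}$ derivative is Lipschitz with constant $L_1=(2\pi k/\delta)^k$. It vanishes at $-2\alpha\sum_iv_i\in B$. If $|\ip{v_n}x|\le\delta$, then $f_n(x)\ge(1+\beta)^{-n}(\alpha-\delta)\ge\eps_1$, where $\eps_1=e^{-k}\alpha/2$. Since $k/\beta=\max\{k,n\}$,
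\[
L_1/\eps_1=4(24\pi e)^k\,\Psi(n)<256^{k+1}\Psi(n)\le\Psi(2^{16}n)\le Q .
\]
So $(L/L_1)f_n$ is admissible, and success on it requires $|\ip{v_n}{\hat x}|>\delta$. We suppress the scaling factor from now on.

\medskip\noindent\textbf{Hiding.}
Call $x$ \emph{$t$-good} if $|\ip{v_i}x|\le\delta$ for all $i\ge t$. In that case every $z\in C_\delta(V^\top x)$ has $|z_i|\le\alpha\beta/3$ for $i\ge t$. As $(1+\beta)(1-\beta/3)\ge1+\beta/3$, the $t^{th}$ term of $H_n$ dominates all later terms on this cube. Hence $f_n=f_t$ near $x$.

Given $v_1,\dots,v_{t-1}$, each later $v_i$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. For a uniform unit vector $v\in\R^m$ and a fixed $x$ with $\|x\|\le1$, we have $\Pr(|\ip vx|>\delta)\le2e^{-m\delta^2/2}$ \cite[Lemma 2.2]{Bal97}. So a fixed $P$-tuple contains a point that is not $t$-good with conditional probability at most $q=2nPe^{-d\delta^2/4}$. Since $\delta^{-2}\le144n^3$ and $d\ge2^{48}n^3\log(NP)$, we have $q\le1/(400n^2)$.

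\medskip\noindent\textbf{The hybrid argument.}
Suppose the algorithm has $T<n$ rounds. Consider the modified run in which round $t$ uses $O_{f_t}$, and let $\psi_t$ be its state just before round $t$. This state depends only on $v_1,\dots,v_{t-1}$. The oracles $O_{f_n}$ and $O_{f_t}$ act identically on tuples of $t$-good points, so
\[
\E\|(O_{f_n}-O_{f_t})\psi_t\|^2\le4q .
\]
By telescoping, the final states of the true and modified runs are at distance at most $\sum_t\|(O_{f_n}-O_{f_t})\psi_t\|$. The expectation of this sum is at most $2n\sqrt q$.

The output distribution of the modified run depends only on $v_1,\dots,v_{n-1}$, so that run succeeds with probability at most $q$. The probabilities of a measurement outcome in two states differ by at most twice the distance between the states. Averaged over $V$, the true run therefore succeeds with probability at most $q+4n\sqrt q<1/3$. Some fixed $V$ satisfies the same bound.
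\end{proof}

\end{document}
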